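# Tiny Groups Outlast Corrupt Majorities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Signed messages let Byzantine broadcast tolerate a corrupt majority, but the classical protocol needs a number of rounds linear in the number of parties, $n$. Faster protocols delegate the work to a small random ***group***.

When a large constant fraction of the parties is corrupt, the known ways to choose this group rely on trusted setup or on time-lock puzzles. We show that neither is needed.

Suppose any constant fraction of the parties is good, and let $\delta$ be the error probability. Against a static adversary that sees every coin toss, signatures alone give broadcast in $O(\log(n/\delta))$ rounds, and we prove a matching lower bound for $\delta\le 1/n$. With commitments from injective one-way functions, the same upper bound holds against an adaptive adversary. Against a static one, commitments and tiny groups give $O(\log\log n+\log(1/\delta))$ rounds.

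## I. Introduction

In Byzantine broadcast, a sender delivers a bit to $n$ parties, up to $t$ of which are ***bad***. The ***good*** parties must agree even if the sender lies. With signatures, Dolev and Strong [1] solve the problem for every $t$ in $t+1$ rounds, and no deterministic protocol is faster.

Randomized protocols save time by counting only the signatures of a small group. This works for two reasons:

- A chain of signatures cannot be longer than the group, so the group size bounds the number of rounds.
- One good member suffices to pass a bit on to everyone.

Where does the group come from? The parties must agree on it, and agreement is the problem being solved. The known ways around this have costs:

(i) *Cost of Trust.* A dealer can supply the randomness, but a dishonest dealer breaks the protocol.

(ii) *Cost of Timing Assumptions.* Time-lock puzzles can replace the dealer, but they assume a bound on how fast the adversary computes.

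(iii) *Cost of a Union Bound.* Each party can lead its own group, but making all $n$ groups safe calls for size $\Theta(\log n)$.

This raises a question: *How fast can we broadcast against a corrupt majority when nobody is trusted?*

We start from the work of Jaiyeola, Patron, Saia, Young and Zhou [2] on overlay networks. They give each participant a group that is too small for a union bound, count the groups that go bad, and use each generation of groups to build the next. Carrying this idea over to broadcast, we find: **No trusted setup is needed for logarithmically many rounds, and tiny groups bring the dependence on $n$ down to $\log\log n$ against a static adversary.**

### A. Defining Setup-Free Broadcast

A protocol has ***error*** $\delta$ if the following holds against every adversary:

*Except with probability $\delta$, all good parties output the same bit, which is the sender's input if the sender is good.*

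The protocol is ***setup-free*** if the only preparation is that each party publishes a signature verification key of its choice. The adversary sees the keys and the code before corrupting anyone.

**Why not derive a group from the keys?** The adversary would corrupt that group. The same goes for a group derived from a public random string.

**Why not toss a coin?** Protocols for selecting a group despite a corrupt majority [3], [4] assume a broadcast channel.

### B. Related Work

**Broadcast Without Trusted Randomness.** For $t=n/2+k$, Garay, Katz, Koo and Ostrovsky [5] achieve $O(k^2)$ expected rounds, and Fitzi and Nielsen [6] achieve $O(k)$. To our knowledge, no setup-free protocol with $o(n)$ rounds was known for $t=0.51n$, even against a static adversary.

**Broadcast With Setup.** Given trusted key generation and a constant fraction of good parties, Chan, Pass and Shi [7] achieve $O(\log(1/\delta))$ rounds against an adaptive adversary. Wan et al. [8] achieve expected constant rounds, also with trusted setup.

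The closest work is by Alexandru et al. [9], who replace the dealer by a uniform reference string, non-interactive zero-knowledge proofs and time-lock puzzles. We share their outer structure: moderated gradecast with many grades, followed by the protocol of [7]. We remove all three assumptions.

**Lower Bounds.** Garay et al. [5] prove that $\Omega(n/(n-t))$ rounds are needed. For linear $t$, an $r$-round protocol has error at least $r^{-O(r)}$ [10], [11], and this is attained with an honest majority and a trusted coin [12]. We raise the bound to $2^{-O(r)}$ for a static adversary with full information. Bounds for adaptive full-information adversaries [13], [14] do not apply to a static one.

**Borrowed Techniques.** Gradecast is due to Feldman and Micali [15], with a many-grade version for corrupt majorities in [5]. Having a leader stand in for the broadcast channel comes from [16], [17], and [17] uses it for group selection when $t<n/(3+\epsilon)$. We also use Feige's lightest-bin rule [3]. Our epochs resemble the sifting of Alistarh and Aspnes [18].

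### C. Our Model and Preliminaries

The network is complete and synchronous. Let $h=n-t\ge2$, $\varepsilon=h/n$ and $0<\delta\le1/2$. We take $n$ to be sufficiently large.

**The Adversary.** The adversary reads all messages and moves last in each round. We consider three types.

- A ***full-information*** adversary fixes the bad parties before the execution. It has unlimited computing power and sees every coin as it is tossed.
- A ***static*** adversary also fixes them beforehand. It is a polynomial-size circuit and does not see the coins of good parties.
- An ***adaptive*** adversary is a polynomial-size circuit that may corrupt a party at any time and learn its whole state. As in [7], it cannot retract messages: the parties that are good at the start of a round compute and send simultaneously, and those messages are delivered.

**Signatures and Commitments.** Signatures are ideal, as in [1]. Every signed message names the step it belongs to, and malformed messages are ignored.

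Our commitments are non-interactive, perfectly binding, and hiding against polynomial-size circuits. They exist without setup if injective one-way functions secure against such circuits exist [19]. When we use them, $n$ is polynomial in the security parameter, and $\mathrm{negl}$ is a negligible function of that parameter.

**Theorem 1** (Chernoff Bounds [20]). *Let $X$ be a sum of independent indicators. For $0<\eta<1$ and $R\ge 6E[X]$,*
$$\Pr(X\le(1-\eta)E[X])\le e^{-\eta^2E[X]/2},\qquad \Pr(X\ge R)\le 2^{-R}.$$

### D. Overview and Our Main Result

Section II gives each party a group and shows that the parties need not agree on which groups are valid. Section III uses tiny groups to thin out the leaders. Section IV hides group membership from an adaptive adversary.

**Theorem 2.** *There are setup-free broadcast protocols, with polynomial computation and communication, that give the following guarantees.*

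*(a) With signatures alone, against a full-information adversary: error $\delta$ in $O(\varepsilon^{-1}\log(n/\delta))$ rounds.*

*(b) With commitments and constant $\varepsilon$, against a static adversary: error $\delta+\mathrm{negl}$ in $O(\log\log n+\log(1/\delta))$ rounds.*

*(c) With commitments and constant $\varepsilon$, against an adaptive adversary: error $\delta+\mathrm{negl}$ in $O(\log(n/\delta))$ rounds.*

The first two protocols are explicit. The third is non-uniform: it contains a fixed public table, shown to exist in Lemma 8, that works against all adversaries.

**Can we do better?** In the setting of part (a), not when the error must be polynomially small. Section V proves:

**Theorem 3.** *For every $\beta\in(0,1/2]$ there are $c,C>0$ such that the following holds. If $t\ge\beta n$ and $1\le r\le cn$, every $r$-round setup-free protocol has error at least $\frac18e^{-Crh/n}$ against a full-information adversary.*

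Together with Theorem 2(a) and [1], this gives:

**Corollary 1.** *For $\beta n\le t\le n-2$ and $\delta\le1/n$, the round complexity of setup-free broadcast against a full-information adversary is*
$$\Theta\!\left(\min\left\{n,\ \frac{n}{n-t}\log\frac1\delta\right\}\right).$$

## II. The Static Case

Let $\lambda=\lceil32\ln(n/\delta)\rceil$. If $h<2\lambda$, then [1] already takes $O(\lambda/\varepsilon)$ rounds, so assume $h\ge2\lambda$. Let $B$ be the largest power of two not exceeding $h/(2\lambda)$, and let $K=\lfloor n/B\rfloor$. Then
$$2\lambda\le K\le4\lambda/\varepsilon .$$

### A. Graded Groups

**Gradecast.** A gradecast with $L$ levels lasts $2L$ rounds. In round 1, its source signs a message and sends it to everyone. Each party forwards to everyone the first two distinct signed messages it receives, each in the round after receipt.

For $1\le\ell\le L$, a party ***accepts*** a message ***at level*** $\ell$ if it received that message by round $\ell$ and no other by round $2L+1-\ell$. Higher levels are thus more lenient.

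**Polls.** A ***slot*** is a label with a designated party as its ***leader***. All slots are processed in parallel. A ***poll*** for a slot has two steps:

1. Every party gradecasts a ***contribution***.
2. The leader gradecasts a ***report***. For each party, this lists the contribution that the leader accepted at level $L$, or a blank if there was none.

For $1\le\ell<L$, a party finds the report ***faithful at level*** $\ell$ if it accepted the report at level $\ell$, and the report contains every contribution that it accepted at level $L-\ell$.

**Graded Families.** Each of our protocols tells a party which slots are ***valid*** at each level $1,\dots,2k+3$. Good parties that find a slot valid assign it the same group. We have a ***graded family of size*** $k$ if:

- *S1.* Some slot is valid at level 1 for all good parties.
- *S2.* A slot valid at level $\ell<2k+3$ for one good party is valid at level $\ell+1$ for all of them.
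- *S3.* If a slot is valid for some good party at some level, its group has at most $k$ members and includes a good party.

**The Relay Protocol.** Given a graded family, we run the following variant of [7] for $2k+3$ rounds. In round 1, the sender signs its input and sends it to everyone. An ***endorsement*** of a bit $x$ is a party's signed statement supporting $x$.

After round $\tau$, a party ***adopts*** $x$ if it has not yet done so, it holds the sender's signature on $x$, and some slot valid for it at level $\tau$ has a group $T$ such that:

- the party holds endorsements of $x$ by $\lfloor(\tau-1)/2\rfloor$ members of $T$; and
- if $\tau$ is even, the party belongs to $T$.

It then endorses $x$. In the next round it sends everyone this endorsement and the signatures it relied on. At the end, a party outputs 1 if it adopted only 1, and outputs 0 otherwise.

**Choosing the Groups.** Each party leads one slot, which is polled once with $L=2K+4$. Each contribution is a uniformly random bin in $\{1,\dots,B\}$. The slot is valid at level $\ell$ if its report is faithful at that level. Its group $G$ is the set of parties in the least populated bin of the report, with ties broken by index.

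### B. Analysis

**Lemma 1.** *In a gradecast:*

*(i) all good parties accept a good source's message at level 1;*

*(ii) if a good party accepts a message at level $\ell<L$, all good parties accept it at level $\ell+1$;*

*(iii) at most one message is accepted by good parties, over all levels.*

*Proof.* Part (i) holds because a good source signs only one message.

For (ii), let $p$ accept $M$ at level $\ell$. It forwards $M$, so everyone has $M$ by round $\ell+1$. If a good party had another message by round $2L-\ell$, it would forward a message other than $M$ to $p$ by round $2L+1-\ell$. This contradicts $p$'s acceptance.

For (iii), an accepted message reaches everyone by round $L+1$, which rules out accepting any other. ∎

**Lemma 2.** *In a poll:*

*(i) a good leader's report is faithful at level 1 for all good parties;*

*(ii) a report faithful at level $\ell\le L-2$ for one good party is faithful at level $\ell+1$ for all of them;*

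*(iii) at most one report is faithful for good parties, over all levels, and it contains every good party's contribution.*

*Proof.* For (i), the leader accepts at level $L$ whatever a good party accepts at level $L-1$.

For (ii), let the report be faithful for $p$, and let $q$ be good. Then $q$ accepts it at level $\ell+1$. A contribution that $q$ accepts at level $L-\ell-1$ is accepted by $p$ at level $L-\ell$, so it is in the report.

Part (iii) follows from Lemma 1, since good contributions are accepted at every level. ∎

**Lemma 3.** *Given a graded family, the relay protocol achieves broadcast.*

*Proof.* If the sender is good, then by S1 every good party adopts its input after round 1. The sender never signs the other bit.

For agreement, it suffices to show that if one good party adopts $x$, all do. Let $\tau$ be the first round after which a good party $p$ adopts $x$. Let $T$ be the group it uses, and let $j=\lfloor(\tau-1)/2\rfloor$. No good party has sent an endorsement of $x$ yet, so the $j$ endorsers are bad. By S3, $j\le k$.

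We claim that a good member of $T$ adopts $x$ by the end of round $2j+2$. If $\tau=2j+2$, then $p$ is such a member. If $\tau=2j+1$, take a good member $q$, which exists by S3. In round $2j+2$ it receives the signatures from $p$, and the slot is valid for it by S2. So $q$ adopts $x$ then, if not earlier.

After round $2j+3\le2k+3$, every good party therefore holds $j+1$ endorsements from $T$. By S2 it adopts $x$. ∎

**Lemma 4.** *Consider at most $n^4$ polls whose contributions are uniformly random bins in $\{1,\dots,B\}$. Except with probability $\delta/n^3$, every faithful report gives a group $G$ with at most $K$ members, at least $\lambda$ of them good.*

*Proof.* The least populated bin has at most $K$ members. In expectation, at least $h/B\ge2\lambda$ good parties choose any given bin. By Theorem 1, fewer than $\lambda$ do so with probability at most $e^{-\lambda/4}\le(\delta/n)^8$. Take a union bound over polls and bins, and apply Lemma 2(iii). ∎

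*Proof of Theorem 2(a).* Lemmas 2 and 4 give a graded family of size $K$, except with probability $\delta$. The poll and the relay protocol take $O(K)$ rounds. ∎

## III. Shrinking the Groups

Let $\varepsilon$ be constant. We may assume $\delta\ge1/n$, since otherwise part (a) suffices. Thus $K=\Theta(\log n)$.

**Algorithmic Overview.** The groups above are large because there are $n$ of them and all must be safe. We reduce the number of slots through ***epochs*** of $O(1)$ rounds each.

In an epoch, each slot holds a lottery drawn by a tiny group. Some tiny groups go bad and let their leaders win. This is affordable, because these slots are few. The winners then nominate the leaders of the next epoch.

### A. Building New Groups

Each party enters an epoch with a ***vote***, which is a set of at most $K$ parties. The votes are ***$m$-concentrated*** if some set of at most $m$ good parties meets every good party's vote. Initially each party votes for itself, so the votes are $n$-concentrated.

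An epoch has public parameters $m\le n$, $k\le K$ and $L$. Let $b=\lceil K/k\rceil$. The slots are the pairs $(v,a)$, where $v$ is the leader and $1\le a\le2n/\varepsilon$. Good parties take part in the polls of all slots, with fresh coins for each.

1. **Voting.** Each party gradecasts its vote. Slot $(v,a)$ is ***open at level*** $\ell$ for a party if $a\le 2mw/h$, where $w$ counts the votes containing $v$ that the party accepted at level $\ell$.
2. **The large group.** A poll defines $G$ as in Section II. The leader attaches to its report a commitment to a uniformly random ***ticket*** $u\in\{0,1\}^n$.
3. **The tiny group.** In a second poll, each party contributes a uniformly random small bin in $\{1,\dots,b\}$ and a uniformly random bit. Counting only members of $G$, let $T$ be the least populated small bin of the report. Then $|T|\le k$.
4. **The lottery.** The leader sends everyone its opening. The slot ***wins*** if the reported bit of each $p\in T$ equals $u_p$.

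A slot is valid at level $\ell$ if it is open and both reports are faithful at that level. Each party picks a slot that is valid for it at level 1 and that it has seen win. Its next vote is that slot's large group $G$. If there is no such slot, it votes for itself.

**Schedule.** Let $m^*=(12K^2/\varepsilon)^{64/\varepsilon}$, which is polylogarithmic in $n$. Start with $m=n$. While $m>m^*$, run an epoch with $L=2$ and $k=\lfloor\frac12\log_2m\rfloor$, and then replace $m$ by $m^{1-\varepsilon/64}$.

Finally, run steps 1–3 once more, with
$$k=\min\left\{K,\ \left\lceil\frac{16}{\varepsilon}\ln\frac{4mK^2}{\varepsilon\delta}\right\rceil\right\},\qquad L=2k+4 .$$
The tiny groups of this last epoch are used in the relay protocol.

### B. Analysis

Call a slot ***live*** if it is open for some good party at some level.

**Lemma 5.** *At most $2mK/\varepsilon$ slots are live. If the votes are $m$-concentrated, at least $m$ slots have good leaders and are valid at level 1 for all good parties.*

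*Proof.* By Lemma 1(iii), good parties accept at most $n$ votes in total. So at most $(2m/h)nK$ slots are live.

Let $Z$ witness concentration, and let $w_v$ count the good votes containing $v$. Then $\sum_{v\in Z}w_v\ge h$, so
$$\sum_{v\in Z}\lfloor2mw_v/h\rfloor\ge2m-|Z|\ge m .$$
These slots are valid by Lemmas 1(i) and 2(i). ∎

Consider a live slot whose first report is faithful for some good party, and whose group $G$ has at least $\lambda$ good members. By Lemma 2(iii) and perfect binding, $G$ and $u$ are fixed before step 3. If the commitment has no opening, set $u=0^n$.

A good member $p$ of $G$ ***spoils*** the small bin it chooses if its bit differs from $u_p$. Call the slot ***red*** if some small bin is unspoiled.

Outside the failure event of Lemma 4, a valid slot that is not red has a good spoiler in $T$, by Lemma 2(iii). Such a slot cannot win, and its tiny group includes a good party.

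**Lemma 6.** *Given the execution before step 3, slots are red independently, each with probability at most $Ke^{-\varepsilon k/16}$.*

*Proof.* A given small bin is unspoiled with probability at most $(1-\frac1{2b})^\lambda\le e^{-\lambda/(2b)}$. We have $b\le2K/k\le8\lambda/(\varepsilon k)$, so this is at most $e^{-\varepsilon k/16}$. There are $b\le K$ small bins. Redness depends only on the good parties' fresh coins for that slot. ∎

**Lemma 7.** *Consider an epoch with $m>m^*$. Outside the failure event of Lemma 4 and an event of probability $2^{1-\lambda}+\mathrm{negl}$, if the old votes are $m$-concentrated, then the new votes are $m^{1-\varepsilon/64}$-concentrated.*

*Proof.* First, we show that some good leader wins. Let $F$ be the event that at least $m$ slots have good leaders and are valid at level 1 for all good parties, yet none of them wins. It can be decided efficiently from the tickets and the execution before step 4.

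Replace the good leaders' commitments in this epoch by commitments to $0^n$, and stop before step 4. By hiding, $\Pr(F)$ changes negligibly. The tickets are now independent of the execution, so each such slot wins independently with probability at least $2^{-k}\ge m^{-1/2}$. Hence
$$\Pr(F)\le e^{-\sqrt m}+\mathrm{negl}\le2^{-\lambda}+\mathrm{negl}.$$
Outside $F$, Lemma 5 shows that every good party sees a valid winner.

Second, we count red slots. Since $k\ge\frac12\ln m$, Lemmas 5 and 6 bound their expected number by
$$\frac{2K^2}{\varepsilon}\,m^{1-\varepsilon/32}\le\frac16\,m^{1-\varepsilon/64}.$$
By Theorem 1, there are at most $m^{1-\varepsilon/64}$ of them, except with probability $2^{-\lambda}$.

Every new good vote is the large group of a red slot. Choosing one good member from each such group witnesses concentration. ∎

*Proof of Theorem 2(b).* Each epoch multiplies $\log m$ by $1-\varepsilon/64$, so there are $O(\log\log n)$ epochs. By Lemmas 4 and 7, except with probability $\delta/2+\mathrm{negl}$, the conclusion of Lemma 4 holds throughout and the last epoch starts with $m$-concentrated votes.

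In that epoch, S1 follows from Lemma 5, and S2 from Lemmas 1(ii) and 2(ii). If $k=K$, then $T$ contains the good members of $G$. Otherwise, by Lemmas 5 and 6, a red slot exists with probability at most $(2mK^2/\varepsilon)e^{-\varepsilon k/16}\le\delta/2$. This gives S3.

Since $m\le m^*$, the last epoch and the relay protocol take $O(k)=O(\log\log n+\log(1/\delta))$ rounds. ∎

## IV. The Adaptive Case

An adaptive adversary can corrupt any small public group. As in [7], we therefore use a secret group for each bit. Parties first commit to tickets, and a later seed decides which tickets grant membership.

The adversary can choose most of the seed. However, we arrange that only polynomially many seeds produce an oversized group, and the good part of the seed avoids them all.

### A. Choosing Secret Groups

Let $\varepsilon$ be constant, and let $\Sigma$ be an alphabet of size $\lceil24/\varepsilon\rceil$. A ***seed*** is a string over $\Sigma$ of length at most $K$. Set $k=\lceil3K\log_2|\Sigma|\rceil$ and $L=2k+4$.

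**Lemma 8.** *There is a map $\mathrm{Enc}$ from seeds to $\mathbb Z_B^n$, efficiently computable from a table of polynomial size, with the following property. For each $u\in\mathbb Z_B^n$, fewer than $n^2$ seeds $y$ have $\mathrm{Enc}(y)$ agreeing with $u$ in $k$ or more positions.*

*Proof.* Choose the entries $\mathrm{Enc}(y)_p$ uniformly and $kn^2$-wise independently. To do so, evaluate a random polynomial over a sufficiently large field of characteristic two, and keep $\log_2B$ bits. The coefficients form the table.

There are $N\le2|\Sigma|^K$ seeds, so $N2^{-k}\le1/n$. Also $k\ge2en/B$, so $\binom nkB^{-k}\le2^{-k}$. Take a union bound over $u$, over sets of $n^2$ seeds, and over $k$ positions for each seed. The property fails with probability at most $n^n(N2^{-k})^{n^2}\le n^{n-n^2}<1$. ∎

**Sealed Gradecast.** A party corrupted just after speaking could cancel its contribution by signing a second one. To prevent this, the source first gradecasts a commitment. Then $L$ further rounds begin, in the first of which it sends everyone the opening. A party that accepted the commitment at any level forwards the first correct opening it receives.

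The value is accepted at level $\ell$ if the commitment was accepted at level $\ell$ and an opening arrived within $\ell$ of these rounds.

**The Protocol.** Each party leads one slot, which is polled twice.

1. Each party $p$ contributes commitments to two uniformly random tickets $u_{p,0},u_{p,1}\in\mathbb Z_B$.
2. Using sealed gradecast, each party contributes a uniformly random bin in $\{1,\dots,B\}$ and a uniformly random symbol of $\Sigma$. The seed $y$ lists the symbols in the report's least populated bin, in order of party index.

The slot is valid at level $\ell$ if both reports are faithful at that level. Its group $T_x$ for bit $x$ consists of the parties $p$ whose ticket in the first report satisfies $u_{p,x}=\mathrm{Enc}(y)_p$.

We run the relay protocol with $T_x$ as the group for $x$. An endorsement of $x$ includes the openings of all the endorser's tickets for $x$, so membership can be checked.

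After committing, a party ***uses*** a ticket for $x$ in only two situations: when it endorses $x$, and when membership is the one remaining condition for adopting $x$ through that slot. In either case, a member endorses $x$ at once.

### B. Analysis

Lemmas 1 and 2 hold for the parties that are still good when the relevant gradecast or poll ends. They also hold for sealed gradecast: openings are forwarded in one round, and binding gives uniqueness. Moreover, a faithful second report contains the contribution of every party that was good *when the openings were sent*.

The next lemma handles openings under adaptive corruption. It is proved in the Appendix.

**Lemma 9.** *Let each party commit to an independent uniform element of $\mathbb Z_M$, where $M$ is polynomial. A polynomial-size process sees the commitments and inspects them one at a time, in an adaptive order, receiving each opening. Before each inspection, it declares whether the inspection counts and names an offset in $\mathbb Z_M$. Suppose at least $h$ inspections always count. Then the list of the first $h$ counted values, each minus its offset, is computationally indistinguishable from uniform.*

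**Lemma 10.** *Except with probability $\delta/2+\mathrm{negl}$, every valid slot has $|T_0|,|T_1|\le k$.*

*Proof.* Fix a slot and the execution through its first poll. If there is a faithful first report, it determines two ticket vectors, where we fill undefined entries arbitrarily. By Lemma 8, the set $Y$ of seeds that would give a group larger than $k$ has at most $2n^2$ elements.

Apply Lemma 9 to the second contributions, with zero offsets. The process simulates the execution. A corruption before the openings are sent is an uncounted inspection. The remaining contributions are counted, in order of party index.

Call a list of $h$ contributions *unlucky* if some bin gets fewer than $\lambda$ of them, or if the first $\lambda$ symbols in some bin form a subsequence of a seed in $Y$. A uniform string of $\lambda$ symbols is a subsequence of a given seed with probability at most
$$\binom K\lambda|\Sigma|^{-\lambda}\le\left(\frac{eK}{\lambda|\Sigma|}\right)^{\lambda}\le2^{-\lambda}.$$
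So a uniform list is unlucky with probability at most $n(e^{-\lambda/4}+2n^22^{-\lambda})\le\delta/(2n)$.

A polynomial-size circuit with $Y$ built in can test for this. Hence the real list obeys the same bound, up to $\mathrm{negl}$. If it is not unlucky, the seed of a faithful second report lies outside $Y$. Take a union bound over the slots. ∎

**Lemma 11.** *Except with probability $\delta/2+\mathrm{negl}$, the following holds for every valid slot and bit $x$. Some member of $T_x$ either is good when it first uses its ticket, or is never corrupted.*

*Proof.* Apply Lemma 9 to the slot's tickets for $x$. A ticket is inspected when it is first used or its owner is corrupted, or at the end if neither happens. Only inspections caused by corruption are uncounted, so at least $h$ count.

Counted inspections occur after the seed $y$ is fixed; use a default seed if the slot has none. We may therefore take $\mathrm{Enc}(y)_p$ as the offset for party $p$. A zero in the list is then a member as required. A uniform list has no zero with probability $(1-1/B)^h\le e^{-2\lambda}$. Take a union bound over $n$ slots and two bits. ∎

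*Proof of Theorem 2(c).* Lemma 2 gives S1 and S2. Assume the conclusions of Lemmas 10 and 11. Repeat the proof of Lemma 3, with $p$ the first party to adopt $x$ while still good. Its messages are delivered, and $j\le k$ by Lemma 10.

Only the case $\tau=2j+1$ needs a new argument. Every party that is still good when it acts on round $2j+2$ has used its ticket by then. Indeed, it has already endorsed $x$, or it meets all conditions for adoption other than membership.

So the member given by Lemma 11 endorses $x$ while good, in time for round $2j+3$. It is not one of the $j$ earlier endorsers, which were already corrupt. Everyone thus obtains $j+1$ endorsements, as before.

The protocol takes $O(k)=O(\log(n/\delta))$ rounds. ∎

## V. A Lower Bound

We now prove Theorem 3. In each round, every party draws coins from a finite probability space. Let $\mu$ be the product law of one round's coins. Messages and outputs are functions of a party's view. For a law $\nu$ on coin vectors, $\nu_S$ is its marginal on the set $S$ of parties, and $\mathrm{KL}$ is relative entropy.

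**Overview of Analysis.** We follow the valency method [21]. We construct a random *plan* for an execution that ends in disagreement, in which only $O(r)$ parties visibly misbehave. The plan needs unusual coins, but they look almost ordinary on a random set of good parties. The bad parties can supply the rest.

### A. Building a Plan

Let $\gamma=\beta/4$. Define the ***cost*** of $\nu$ as $E_S\,\mathrm{KL}(\nu_S\|\mu_S)$, where $S$ contains each party independently with probability $1-\gamma$. The cost is at most $\mathrm{KL}(\nu\|\mu)$. The following is proved in the Appendix.

**Lemma 12.** *Let $g$ be a Boolean function that takes each value with $\mu$-probability at least $a>0$. There is a law of cost at most $\ln(4/(a\gamma))$, supported on vectors at which changing a single party's coins can change $g$.*

A ***configuration*** $\sigma$ is a list of $n$ views. Let $\sigma z$ be the result of one fault-free round from $\sigma$ with coins $z$.

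After round $r$, a configuration has ***value*** 1 if more than $n/2$ parties output 1, and value 0 otherwise. At earlier times, the value of $\sigma$ is the more likely value of $\sigma z$, with ties going to 1. Two configurations form a ***critical pair*** if they have different values and differ in only one party's view.

**Splitting.** Suppose that two outcomes of a round have different values. Suppose also that they arise from two versions of one party $p$, while all other parties have the same earlier views and the same coins. Pass from one outcome to the other by replacing the $n$ views one at a time. The first change of value gives a critical pair, differing at some party $q$. In this pair, $p$ has sent one version of its messages to some parties and the other version to the rest. We ***mark*** $p$ and $q$.

**Continuing.** Let $\sigma_0,\sigma_1$ be a critical pair with values 0 and 1. Let $g_i(z)$ be the value of $\sigma_iz$, so that $\Pr(g_i=i)\ge1/2$.

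- If $\Pr(g_0=1)\ge1/4$, draw $z$ from Lemma 12 applied to $g_0$ with $a=1/4$. Let $z'$ be the first single-party change of $z$ that changes $g_0$. Split $\sigma_0z$ and $\sigma_0z'$.
- Otherwise, $\Pr(g_0=0,\ g_1=1)\ge1/4$. Draw $z$ from $\mu$ conditioned on this event, and split $\sigma_0z$ and $\sigma_1z$.

Either way, we reach a new critical pair at cost at most $\ln(16/\gamma)$.

**Starting.** If the two initial configurations have different values, they form a critical pair, and we mark the sender.

Otherwise, some input $x$ has initial value $1-x$. We may assume the error is at most $1/2$, so a fault-free run on $x$ changes value with probability at least $1/2$. For some round $s$, it changes value in that round with probability at least $1/(2r)$. Hence, with probability at least $1/(4r)$, the configuration before round $s$ has chance at least $1/(4r)$ of changing value.

Draw the first $s-1$ rounds conditioned on this event. By the chain rule, their total expected cost is at most $\ln(4r)$. In round $s$, apply Lemma 12 with $a=1/(4r)$, and split.

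This defines a law $Q$ on plans. A plan is determined by its coin vectors $z_1,\dots,z_r$. Let $\nu_s$ be the law of $z_s$ given the earlier ones. The plan has these properties:

- The expected total cost of the $\nu_s$ is $O(r)$.
- The set $D$ of marked parties has size at most $2r+1$.
- Parties outside $D$ follow the protocol.
- Each output bit is produced by at least $n/2-1-|D|$ parties outside $D$, since the last pair is critical.

### B. Analysis

*Proof of Theorem 3.* Take $c=\gamma/6$, so that $|D|\le\gamma n/2$. We may assume that $h$ exceeds a large constant depending on $\gamma$, since raising $h$ to that constant weakens the adversary and changes only $C$.

Let $\rho=h/((1-3\gamma)n)$, which is at most $1-\gamma$. Let $H_1$ contain each party independently with probability $\rho$. Form $H$ by deleting each member of $H_1$ independently with probability $\gamma$. If $|H|\ge h$, the adversary corrupts everyone outside $H$.

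*Steering the coins.* Given $H_1$, generate a plan as follows. In round $s$, the parties in $H_1$ toss fresh coins. The other coins are drawn from $\nu_s$ conditioned on these, and the process gives up if that is impossible. Call the resulting law $P_{H_1}$. By the chain rule,
$$\mathrm{KL}(Q\|P_{H_1})=\sum_sE_Q\,\mathrm{KL}\big((\nu_s)_{H_1}\,\|\,\mu_{H_1}\big).$$

For a product reference law, keeping each coordinate independently with probability $\alpha$ retains, in expectation, at most an $\alpha$-fraction of the relative entropy. This is Shearer's inequality: expand by the chain rule, and note that by convexity, conditioning on fewer coordinates cannot increase a term.

Taking $\alpha=\rho/(1-\gamma)$ gives
$$\kappa:=E_{H_1}\mathrm{KL}(Q\|P_{H_1})=O(\rho r).$$

*A likely event.* Let $W$ be the event that the plan is completed and:

- $|H_1\cap D|\le4\rho(2r+1)$;
- $|H_1\setminus D|\ge(1-\gamma)\rho n$;
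- each output bit is produced by at least $h/8$ members of $H_1\setminus D$.

If the plan is drawn from $Q$ independently of $H_1$, then Markov's inequality and Theorem 1 give $\Pr(W)\ge1/2$.

For any two laws $Q'$ and $P'$, data processing gives $\mathrm{KL}(Q'\|P')\ge Q'(W)\ln(1/P'(W))-\ln2$. Apply this to the joint laws of $H_1$ and the plan. Under steering, $W$ therefore has probability at least $e^{-2\kappa}/4$.

*Covering the marked parties.* The deletions that form $H$ are independent of the steered plan. Given $W$, they remove all of $H_1\cap D$ with probability at least $\gamma^{4\rho(2r+1)}$.

The expected size of $H\setminus D$ is at least $(1-\gamma)^2\rho n\ge(1+\gamma)h$. So, independently and with probability at least $1/2$, this set has at least $h$ members and includes both outputs.

*Carrying out the plan.* When these events hold, every marked party and every party outside $H_1$ is bad. In each round, the adversary sees the coins of $H$, tosses those of $H_1\setminus H$, draws the rest, and sends the planned messages.

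No forgery is needed. By induction on the rounds, each signature in a planned view belongs to a bad party or was actually produced by a good one.

Two good parties then disagree. This happens with probability at least $\frac18e^{-2\kappa}\gamma^{4\rho(2r+1)}\ge\frac18e^{-Crh/n}$. ∎

## VI. Conclusion and Future Work

Broadcast against a corrupt majority needs neither trusted setup nor time-lock puzzles to run in logarithmically many rounds. Against a full-information adversary with linearly many corruptions, we determined the round complexity for all $\delta\le1/n$.

Several questions remain. Can tiny groups be obtained without commitments, or against an adaptive adversary? Can the table of Lemma 8 be made explicit? Our lower bound does not cover protocols that keep secrets, so the optimal dependence on $\delta$ in parts (b) and (c) is also open.

## Appendix: Proofs for Sections IV and V

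**Proof of Lemma 9.** We use Yao's next-symbol argument (see [19]). Let $Y_j$ consist of the first $j$ entries of the real list, followed by uniform entries. It suffices to show that $Y_j$ and $Y_{j-1}$ are indistinguishable. Suppose a circuit distinguishes them with advantage $\alpha$.

Choose a party $p$ and values $a,a'$ uniformly and independently. Obtain a commitment to $a$ or to $a'$, use it as $p$'s commitment, and generate the others honestly. Run the process until it asks to inspect $p$ or announces its $j$-th counted inspection. Unless these are the same inspection, output 0.

Otherwise, give the circuit the first $j-1$ entries, then $a$ minus the announced offset, then uniform entries. Output its answer.

If the commitment is to $a$, we output 1 with $1/n$ times the circuit's acceptance probability on $Y_j$. If it is to $a'$, the same holds with $Y_{j-1}$. We never open $p$'s commitment, so hiding implies that $\alpha/n$ is negligible. ∎

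**Proof of Lemma 12.** We adapt the classical energy bound for hitting distributions (see [22]). Let $(X_w)_{w\ge0}$ be the stationary chain that resamples each coordinate at rate 1, and let $N_w$ be its transition operator.

If $S$ contains each coordinate independently with probability $e^{-w}$, then $N_w$ is the average of the orthogonal projections $E[\,\cdot\mid z_S]$. Its eigenvalues on functions of mean zero have the form $e^{-dw}$ with $d\ge1$. In particular, $\langle f,N_wf\rangle$ is non-increasing in $w$ for every $f$.

Let $\tau$ be the first time that $g(X_w)$ changes. Then
$$\Pr(\tau\le1)\ge\Pr\big(g(X_0)\ne g(X_1)\big)\ge2(1-e^{-1})\mathrm{Var}(g)\ge a/2 .$$
Let $\nu$ be the law of $X_\tau$ given $\tau\le1$, and let $f=\nu/\mu$. The chain changes one coordinate at a time, so $\nu$ has the required support.

Define $u\in[\gamma,1]$ by $e^{-u}=1-\gamma$. During $[0,1+u]$, the chain spends expected time $(1+u)\mu(z)$ at each point $z$. Counting only the interval $[\tau,\tau+u]$ on the event $\tau\le1$, the strong Markov property and reversibility give
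$$\frac a2\int_0^u(N_wf)(z)\,dw\le1+u\le2 .$$
Average this over $z\sim\nu$ and use monotonicity to get $\langle f,N_uf\rangle\le4/(a\gamma)$.

Finally, $\nu_S$ has density $E[f\mid z_S]$ with respect to $\mu_S$. Two applications of Jensen's inequality give
$$E_S\,\mathrm{KL}(\nu_S\|\mu_S)\le\ln E_S\big\|E[f\mid z_S]\big\|_2^2=\ln\langle f,N_uf\rangle\le\ln\frac4{a\gamma}.\qquad∎$$
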